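\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Time reversal of the $q$-deformation]{Time reversal of the $q$-deformation:\\ $q$-Gaussian algebras are free group factors for $q^2d<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $d$ $q$-Gaussian variables generate the free group factor $L(\mathbb F_d)$, and the same $C^*$-algebra as $d$ free semicircular variables, whenever $q^2d<1$. This was known for $|q|$ below a small perturbative threshold. We read the dependence of the law on $q$ as a free Fokker--Planck equation and reverse it with a drift built from conjugate variables. The isomorphism is triangular. It also exists for mixed $q_{ij}$-Gaussian variables, finitely or infinitely many, under a Hilbert--Schmidt condition that is close to necessary for triangularity.
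\end{abstract}

\maketitle

\section*{Introduction}

The $q$-Gaussian variables of Bo\.zejko and Speicher \cite{BS91} deform Voiculescu's free semicircular systems by giving a weight $q\in(-1,1)$ to each crossing in the Wick formula. Write $A_q(d)\subset M_q(d)$ for the $C^*$-algebra and the von Neumann algebra generated by $d$ of them, so that $M_0(d)=L(\mathbb F_d)$. A basic question of the theory developed in \cite{BKS} is whether these algebras depend on $q$. For finite $d\geq2$ they are all factors \cite{Ri}, non-injective \cite{Nou} and strongly solid \cite{Av}, and their generators have finite free Fisher information \cite{MS}. For $d=\infty$ they do depend on $q$ \cite{Ca,DY}.

Isomorphisms have been harder to obtain. Guionnet and Shlyakhtenko \cite{GS} proved that $A_q(d)\cong A_0(d)$ and $M_q(d)\cong L(\mathbb F_d)$ for $|q|<q_0(d)$, by applying free monotone transport to the conjugate variables found in \cite{DaSPDE}. Nelson and Zeng \cite{NZ1,NZ2} extended this to mixed variables, where a crossing between the letters $i$ and $j$ has its own weight $q_{ij}$, and to infinitely many such variables under a decay condition. These results are perturbative. They need the conjugate variable $x_i-q\sum_jx_jx_ix_j+\cdots$ to be close to $x_i$ in an $\ell^1$ norm on power series, which already forces $|q|d$ to be small. On the other hand, Shlyakhtenko \cite{Sh04} observed that the operator governing integration by parts is Hilbert--Schmidt exactly when $q^2d<1$, and proved solidity there. To our knowledge, the isomorphism problem has remained open in this range beyond the perturbative regime.

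We solve it in the whole Hilbert--Schmidt range (Corollary \ref{iso}):
\[
q^2d<1\quad\Longrightarrow\quad A_q(d)\cong A_0(d)\ \text{ and }\ M_q(d)\cong L(\mathbb F_d).
\]
For two variables this covers $|q|<1/\sqrt2$. The isomorphism is built one variable at a time. For mixed variables we prove that $x_d$ can be replaced by a semicircular element free from $x_1,\dots,x_{d-1}$, without changing the $C^*$-algebra, as soon as $\sum_{j\le d}q_{dj}^2<1$ (Theorem \ref{main}). This is impossible when $\sum_{j<d}q_{dj}^2>1$ (Proposition \ref{sharp}). We do not decide the isomorphism class of $M_q(d)$ when $q^2d\geq1$.

Our drift has the same form as the one in Dabrowski's time reversal of free diffusions \cite{DaTR}. He showed that a free Brownian motion, read backwards, solves
\[
d\overline X_t=-\overline\xi_t\,dt+d\overline S_t,
\]
where $\overline\xi_t=\partial^*(1\otimes1)$ is the conjugate variable of the current law. Thus the effect of a second order term on the laws can be undone by a drift, obtained by applying $\partial^*$ to the diffusion coefficient. With half of this drift and no noise one gets, formally, a flow with the same marginals that can be run in both directions. Our starting point is that $q$ can play the role of time. If $E_n$ is the projection onto the Wick polynomials of degree $n$, the law $\tau_q$ satisfies the free Fokker--Planck equation
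\[
\frac{d}{dq}\tau_q(P)=\frac14\sum_i\Big\langle\sum_n nq^{n-1}E_n,\ \partial_i\cD_iP\Big\rangle,
\]
whose coefficient is Hilbert--Schmidt when $q^2d<1$. This coefficient is not a positive element of $M\overline\otimes M^{op}$, so there is no underlying process and no stochastic calculus appears below. The reversed drift still makes sense, and we construct the noiseless flow.

The classical counterpart of this flow is Nelson's current velocity \cite{Ne}. In free probability, transport along a time dependent vector field was carried out in \cite{DGS,Je,JLS} for convex potentials or near the semicircular law, and the transport in \cite{Je} is triangular. There the flow is a differential equation for tuples of operators, solved with Lipschitz estimates that hold away from the given law. We have no such estimates. We solve instead the linear transport equation on $L^2$ by the energy method for hyperbolic equations \cite{Ka}, which needs no smallness. Reversibility enters here too. We can estimate directly only the part of the generator that raises the degree, and the part that lowers it is the raising part for the reversed evolution. The recent isomorphisms between free group factors of different ranks \cite{OA}, and the related results of \cite{Sh26}, are not used.

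The paper is organized as follows. Section 1 collects the Wick calculus. Its main points are an estimate on products that raise the degree (Section 1.3) and the rapid decay of conjugate variables (Section 1.4), both valid without any Hilbert--Schmidt condition.

Section 2 starts from a Fokker--Planck equation with a rapidly decreasing coefficient, stated as assumption (A). We define the reversed drift in Section 2.1 and estimate the generator in Section 2.2. In Section 2.3 we solve the equation in both directions and show that the solution is a $*$-isomorphism.

Section 3.1 checks assumption (A) along the deformation. Section 3.2 deduces the isomorphism theorems, and Section 3.3 discusses the sharpness of their hypothesis.

\section{Preliminaries}

\subsection{Terminology}
Fix $d\geq1$ and $0<\rho<1$. Let $\cP=\mathbb C\langle x_1,\dots,x_d\rangle$ with $x_i^*=x_i$, and let $\cP_{\le n}$ be the polynomials of degree at most $n$. For a word $w$ in $1,\dots,d$ we write $x_w$ for the corresponding monomial, $|w|$ for the length and $w^*$ for the reversed word. The free difference quotient and the cyclic derivative are
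\[
\partial_ix_w=\sum_{w=uiv}x_u\otimes x_v,\qquad \cD_ix_w=\sum_{w=uiv}x_vx_u .
\]
We put $(f\otimes g)\#z=fzg$, so that $\tau(\partial_iP\#z)=\tau(z\,\cD_iP)$ for any trace $\tau$. Inner products are linear in the second variable. The norm of a von Neumann algebra is $\|\cdot\|_\infty$, while $\|\cdot\|$ is a Hilbert norm or the norm of a map between Hilbert spaces.

A sequence $\eps(n)\geq0$ is \emph{rapid} if $\eps(n)=O(n^{-k})$ for every $k$. Tail sums, convolutions and polynomial multiples of rapid sequences are rapid. The constants $C$ and the rapid sequences $\eps_j$ below depend only on $d$ and $\rho$, and in Section 2 also on the sequence in assumption (A).

\subsection{Mixed $q$-Gaussian variables}
Let $Q=(q_{ij})$ be a real symmetric $d\times d$ matrix with $|q_{ij}|\le\rho$. The $q$-Gaussian case is $q_{ij}=q$.

A \emph{partial pairing} $\sigma$ of a word $w$ is a set of disjoint pairs of positions, called chords, each joining two equal letters. A chord carries that letter and \emph{covers} the positions strictly between its ends. The weight $Q(\sigma)$ is a product of factors $q_{ab}$: one for each pair of crossing chords, and one for each pair made of a chord and an unpaired position it covers, where $a,b$ are the two letters involved. The unpaired positions form a word $w\setminus\sigma$. If it is empty, $\sigma$ is a \emph{pairing}. The law $\tau=\tau_Q$ and the Wick polynomials $W_w$ are defined by
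\begin{equation}\label{wick}
\tau(x_w)=\sum_{\pi\text{ pairing}}Q(\pi),\qquad x_w=\sum_{\sigma\text{ partial pairing}}Q(\sigma)\,W_{w\setminus\sigma}.
\end{equation}
Thus $W_w$ is $x_w$ plus terms of lower degree, and $W_w^*=W_{w^*}$.

In a pairing of a concatenation $w_1\cdots w_p$, a chord is \emph{external} if its ends lie in different blocks $w_s$. The following lemma is standard (see \cite{EP} for constant $q$).

\begin{lemma}\label{wicklemma}
\begin{enumerate}
\item $\tau(W_{w_1}\cdots W_{w_p})=\sum Q(\pi)$, summed over the pairings of $w_1\cdots w_p$ with only external chords.
\item Let $\theta$ be a function on words that is invariant under rearranging letters, and let $\Theta W_u=\theta(u)W_u$. Then
\[
\tau(x_v\,\Theta(x_w))=\sum_{\pi}Q(\pi)\,\theta(\mathrm{ext}\,\pi),
\]
where $\pi$ runs over all pairings of $vw$ and $\mathrm{ext}\,\pi$ lists the letters of its external chords.
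\end{enumerate}
\end{lemma}

\begin{proof}
A pairing $\pi$ of $w_1\cdots w_p$ amounts to partial pairings $\sigma_s$ of the blocks, together with a pairing $\pi'$ of the words $w_s\setminus\sigma_s$ having only external chords. An internal chord crosses an external one exactly when it covers one of its ends, so $Q(\pi)=Q(\pi')\prod_sQ(\sigma_s)$. By \eqref{wick}, the multilinear form defined on Wick polynomials by the right side of (1) therefore agrees with $\tau(f_1\cdots f_p)$ on monomials. This proves (1), and the same decomposition gives (2).
\end{proof}

Let $H_n$ be the span of the $W_w$ with $|w|=n$. By the case $p=2$, the form $\langle f,g\rangle=\tau(f^*g)$ on $\bigoplus H_n$ is the inner product of the twisted Fock space. In particular $W_u\perp W_v$ unless $v$ is a rearrangement of $u$. We call a vector \emph{pure} if it is a combination of the $W_v$, for $v$ ranging over the rearrangements of one word. We use three known facts.

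\begin{proposition}\label{facts}
\begin{enumerate}
\item \cite{BS94,Sp} $\tau$ is a tracial state, faithful on $\cP$, and the $x_i$ act boundedly on $L^2(\tau)$.
\item \cite{Bo98} $\big\|\sum_{|w|=n}a_wW_w\big\|^2\geq C^{-n}\sum_w|a_w|^2$.
\item \cite{Bo99,Nou} The concatenation map $H_a\otimes H_b\to H_{a+b}$, $W_u\otimes W_v\mapsto W_{uv}$, has norm at most $C$.
\end{enumerate}
\end{proposition}

Let $A_Q\subset M_Q$ be the $C^*$-algebra and the von Neumann algebra generated by the $x_i$ on $L^2(\tau)$. We have $H_n=\cP_{\le n}\ominus\cP_{\le n-1}$, and $E_n$ denotes the projection onto this space. Put
\[
\|f\|_{(k)}^2=\sum_n(1+n)^{2k}\|E_nf\|^2,\qquad \cS_Q=\{f\in L^2(\tau):\|f\|_{(k)}<\infty\text{ for all }k\}.
\]

\subsection{Products of Wick polynomials}
The first part of the next lemma is Bo\.zejko's Haagerup inequality \cite{Bo99}. The decomposition used in the proof is a form of the triple product formula of \cite{CIW}.

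\begin{lemma}\label{product}
\begin{enumerate}
\item For $f\in H_a$ we have $\|f\|_\infty\le C(1+a)\|f\|$. For $F\in H_a\otimes H_a$, seen in $M_Q\overline\otimes M_Q^{op}$, we have $\|F\|_\infty\le C(1+a)^2\|F\|$.
\item Let $F\in H_a\otimes H_b$, $z\in H_r$ and $m>a+b$. Then $E_m(F\#z)=0$ if $r<m-a-b$, and in all cases
\[
\|E_m(F\#z)\|\le C(1+r)^2\|F\|\,\|z\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $f_s\in H_{n_s}$ for $s=1,\dots,4$, with indices read modulo $4$. Sort the pairings that compute $\tau(f_1f_2f_3f_4)$ according to the numbers $\mathbf n=(n_{st})$ of chords joining block $s$ to block $t$, and fix $\mathbf n$. Let
\[
R_s:H_{n_s}\to H_{n_{s,s-1}}\otimes H_{n_{s,s+2}}\otimes H_{n_{s,s+1}}
\]
be the adjoint of concatenation, so that $\|R_s\|\le C$. By Lemma \ref{wicklemma}(1) with $p=2$, $R_sW_w$ is a sum of terms $W_{u_1}\otimes W_{u_2}\otimes W_{u_3}$ over all ways to split $w$ into three subwords of the prescribed lengths. The weight of a term is the product of the entries of $Q$ over the pairs of letters whose order in $w$ differs from their order in $u_1u_2u_3$.

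There are three kinds of crossings. Two chords with exactly one block in common cross precisely when their ends in that block form such an inverted pair. Crossings between chords joining the same two blocks are those counted by the bilinear form $\beta(f,g)=\tau(fg)=\langle f^*,g\rangle$ on $H_{n_{st}}$. Two chords with no block in common cross precisely when one joins $1$ to $3$ and the other joins $2$ to $4$.

Hence the contribution of $\mathbf n$ is computed from $R_1f_1\otimes\dots\otimes R_4f_4$ in two steps. First apply, to the legs $H_{n_{13}}\otimes H_{n_{24}}$ of the first two blocks, the operator
\[
\Gamma(W_u\otimes W_v)=\Big(\prod_{k,l}q_{u_kv_l}\Big)W_u\otimes W_v .
\]
Then contract the six pairs of matching legs with $\beta$.

Call \emph{triangle} a complete contraction of three tensors in which no tensor is contracted with itself. Since $f\mapsto f^*$ is anti-unitary, a triangle has the form $\mathrm{Tr}(T_1T_2T_3)$ with $T_j$ Hilbert--Schmidt. It is therefore bounded by the product of the three Hilbert norms.

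(1) Take the fourth block empty. Then $\mathbf n$ is determined by the three degrees, $\Gamma=1$, and we have a triangle. So left multiplication by $f$ has blocks $\|E_mfE_b\|\le C\|f\|$, which vanish unless $|m-b|\le a$. Summing over $2a+1$ diagonals gives the first bound. A matrix coefficient of $F$ between $H_b\otimes H_{b'}$ and $H_m\otimes H_{m'}$ is obtained by superposing two such contractions, and is again a triangle. There are now $(2a+1)^2$ diagonals.

(2) We bound $\tau(h^*(F\#z))$ for $h\in H_m$. The blocks $1$ and $3$ carry $h^*$ and $z$, and the blocks $2$ and $4$ carry $F$. Expand the contraction between $2$ and $4$ in an orthonormal basis of $H_{n_{24}}$ made of pure vectors. This gives $d^{n_{24}}$ terms. In each of them $\Gamma$ becomes an operator on $H_{n_{13}}$ of norm at most $\rho^{n_{13}n_{24}}$, and what remains is a triangle. So the contribution of $\mathbf n$ is at most
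\[
C\,d^{n_{24}}\rho^{n_{13}n_{24}}\|h\|\,\|F\|\,\|z\|.
\]
Counting letters gives
\[
r=n_{13}+n_{23}+n_{34},\qquad m-a-b=n_{13}-n_{23}-n_{34}-2n_{24}.
\]
Thus $r\geq m-a-b$ if some $\mathbf n$ contributes. Since $m>a+b$, we also get $n_{13}>2n_{24}$, so that $d^{n_{24}}\rho^{n_{13}n_{24}}\le\sup_kd^k\rho^{2k^2}<\infty$. Finally $\mathbf n$ is determined by $n_{23}$ and $n_{34}$, which leaves at most $(1+r)^2$ choices.
\end{proof}

By (1) and Cauchy--Schwarz,
\begin{equation}\label{RD}
\|f\|_\infty\le C\|f\|_{(2)},\qquad\text{and hence}\quad \cP\subset\cS_Q\subset A_Q .
\end{equation}

\subsection{Conjugate variables}
Conjugate variables in the sense of \cite{Vo} were computed for all $q$ by Miyagawa and Speicher \cite{MS}, and for more general twists by Yang \cite{Ya}. We verify their formula here, since we need a bound that is uniform in $Q$.

\begin{lemma}\label{conj}
There are self-adjoint $\xi_i\in\cS_Q$ with $\tau(\xi_iP)=(\tau\otimes\tau)(\partial_iP)$ for all $P\in\cP$, and $\|E_n\xi_i\|\le\eps_0(n)$ for a rapid sequence $\eps_0$.
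\end{lemma}

\begin{proof}
We write $q_{cc'}$ and $q_{ic}$ for the entries of $Q$ indexed by the letters of chords $c,c'$. Define a linear form $\phi$ on $\cP$ by $\phi(W_w)=0$ unless $w=uiv$ with $|u|=|v|=m$ for some $m$, and
\[
\phi(W_{uiv})=(-1)^m\sum_\gamma\ \prod_{c\in\gamma}q_{ic}\prod_{\{c,c'\}\text{ crossing}}q_{cc'}\prod_{\{c,c'\}\text{ nested}}q_{cc'}^2 .
\]
Here $\gamma$ runs over the pairings of $uv$ all of whose chords join $u$ to $v$.

Evaluate $\phi(x_w)$ using \eqref{wick}. A term consists of a position $p$ carrying the letter $i$, a pairing $\pi$ of the other positions, and a subset $\gamma$ of the set $K$ of chords of $\pi$ that cover $p$. The partial pairing in \eqref{wick} is $\sigma=\pi\setminus\gamma$. A chord $c\in\sigma$ covers exactly one end of $s\in\gamma$ if it crosses $s$. It covers both ends if $s$ is nested in $c$, and then $c\in K$. So the term has weight
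\[
Q(\pi)\prod_{c\in K}q_{ic}\prod_{s\in\gamma}(-h_s),\qquad h_s=\prod_{c\in K:\ s\text{ nested in }c}q_{cs}^2,
\]
where $Q(\pi)$ counts only crossings of chords. Summing over $\gamma\subset K$ produces the factor $\prod_{s\in K}(1-h_s)$. It vanishes if $K\neq\emptyset$, because the chord of $K$ that starts furthest to the left has $h_s=1$. The terms with $K=\emptyset$ add up to $(\tau\otimes\tau)(\partial_ix_w)$. Hence $\phi=(\tau\otimes\tau)\circ\partial_i$.

Any two chords of $\gamma$ are crossing or nested, so $|\phi(W_{uiv})|\le m!\,\rho^{m(m+1)/2}$. By Proposition \ref{facts}(2), the norm of $\phi$ on $H_{2m+1}$ is at most $C^{m+1}m!\,\rho^{m(m+1)/2}$, which is rapid. So $\phi=\langle\xi_i,\cdot\rangle$ with $\xi_i\in\cS_Q$, and $\xi_i$ is self-adjoint because $\phi(P^*)=\overline{\phi(P)}$.
\end{proof}

\begin{lemma}\label{blocks}
There is a rapid sequence $\eps_1$ such that, for $h\in H_n$,
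\[
\|(E_a\otimes E_b)\partial_ih\|\le\eps_1(n-a-b)\|h\|\quad\text{if }a+b<n,
\]
and $(E_a\otimes E_b)\partial_ih=0$ if $a+b\geq n$.
\end{lemma}

\begin{proof}
The second statement holds because $\partial_i$ lowers the total degree. Let $a+b<n$, $f\in H_a$ and $g\in H_b$. Apply Lemma \ref{conj} to $P=f^*hg^*$ and use the Leibniz rule. The terms in which $\partial_i$ falls on $f^*$ or $g^*$ pair $h$ with polynomials of degree less than $n$, so they vanish. What remains is
\[
\langle f\otimes g,\partial_ih\rangle=\tau(\xi_if^*hg^*)=\langle f\xi_ig,h\rangle .
\]
Thus $\langle F,\partial_ih\rangle=\langle E_n(F\#\xi_i),h\rangle$ for all $F\in H_a\otimes H_b$. By Lemma \ref{product}(2) we may take $\eps_1(s)=C\sum_{r\geq s}(1+r)^2\eps_0(r)$.
\end{proof}

\section{Construction of the reversed flow}

Only the last variable will move, so we write $\partial=\partial_d$ and $\cD=\cD_d$. Throughout this section we work under the following hypothesis.

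\medskip
\noindent\textbf{Assumption (A).} Let $(Q_t)_{t\in[0,1]}$ be a $C^1$ path of real symmetric matrices with entries in $[-\rho,\rho]$, and write $\tau_t,\cS_t,A_t,M_t$ for the objects attached to $Q_t$. There are vectors $B_t\in L^2(\tau_t)\otimes L^2(\tau_t)$ such that:
\begin{enumerate}
\item $\frac{d}{dt}\tau_t(P)=\langle B_t,\partial\cD P\rangle$ for all $P\in\cP$;
\item $\|(E_a\otimes E_b)B_t\|\le\eps(a+b)$ for a rapid sequence $\eps$ independent of $t$;
\item $t\mapsto\langle B_t,F\rangle$ is continuous for every $F\in\cP\otimes\cP$.
\end{enumerate}
\medskip

Inner products, the spaces $H_n$ and the projections $E_n$ always refer to the current law $\tau_t$. For comparison, adding a free Brownian motion to the last variable gives equation (A.1) with $B_t=\frac12\,1\otimes1$. Then $\partial^*B_t$ is half the conjugate variable, that is, half the compensating drift of \cite{DaTR}.

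\subsection{Reversed drift}
We first trade the second order term in (A.1) for a first order one.

\begin{proposition}\label{drift}
There are self-adjoint elements $\zeta_t\in\cS_t$ and a rapid sequence $\eps_2$ with $\|E_n\zeta_t\|\le\eps_2(n)$, such that the $*$-derivation $\delta_t:\cP\to\cS_t$, $\delta_tP=\partial P\#\zeta_t$, satisfies
\begin{equation}\label{continuity}
\frac{d}{dt}\tau_t(P)=\tau_t(\delta_tP),\qquad P\in\cP .
\end{equation}
Moreover $t\mapsto\tau_t(\zeta_tP)$ is continuous for every $P\in\cP$.
\end{proposition}

\begin{proof}
For $h\in H_n$, Lemma \ref{blocks} and (A.2) give
\[
|\langle B_t,\partial h\rangle|\le\eps_2(n)\|h\|,\qquad \eps_2(n)=\sum_{j<n}(j+1)\,\eps(j)\,\eps_1(n-j),
\]
and $\eps_2$ is rapid. So there is $\eta_t=\partial^*B_t\in\cS_t$ with $\langle\eta_t,h\rangle=\langle B_t,\partial h\rangle$ for all $h\in\cP$. By (A.1), $\frac{d}{dt}\tau_t(P)=\tau_t(\eta_t^*\cD P)$. Apply this to $P^*$, use $\cD(P^*)=(\cD P)^*$ and take complex conjugates. This gives the same identity with $\eta_t$ in place of $\eta_t^*$. Hence $\zeta_t=\frac12(\eta_t+\eta_t^*)$ satisfies \eqref{continuity}.

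The continuity statement follows from (A.3). Finally, $\delta_t$ takes values in $\cS_t$ because left and right multiplication by $x_i$ are bounded and change the degree by one.
\end{proof}

\subsection{The generator and its reversal}
We want to solve $\dot f_t+\delta_tf_t=0$ with $f_t\in\cS_t$. Since the spaces move with $t$, we first identify them with a fixed one. Let $\cF=\bigoplus_n\cF_n$ be a Hilbert direct sum with $\dim\cF_n=d^n$. Define the norms $\|\cdot\|_{(k)}$ on $\cF$ as before, with spaces $\cF^{k}$ and $\cF^\infty=\bigcap_k\cF^{k}$. Let $\cF^{alg}$ be the algebraic direct sum.

A \emph{frame} is a family of unitaries $U_t:\cF\to L^2(\tau_t)$ that map $\cF_n$ onto $H_n$, and such that $U_t|_{\cF_n}$ is $C^1$ in $t$ as a map into $\cP_{\le n}$. One obtains a frame by applying the Gram--Schmidt process to the monomials ordered by degree, since their Gram matrices are positive definite and $C^1$ in $t$. Given a frame, put
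\[
K_t=U_t^{-1}(\dot U_t+\delta_tU_t):\cF^{alg}\to\cF^\infty .
\]
Its blocks $K_{mn}(t):\cF_n\to\cF_m$ are continuous in $t$, by the last statement of Proposition \ref{drift}.

For a $C^1$ curve of polynomials of bounded degree, \eqref{continuity} gives $\frac{d}{dt}\tau_t(P_t)=\tau_t(\dot P_t+\delta_tP_t)$. Put
\[
T_t(a_1,\dots,a_p)=\tau_t(U_ta_1\cdots U_ta_p).
\]
By the Leibniz rule, for $a_1,\dots,a_p\in\cF^{alg}$,
\begin{equation}\label{leibniz}
\frac{d}{dt}T_t(a_1,\dots,a_p)=\sum_{s=1}^pT_t(a_1,\dots,K_ta_s,\dots,a_p).
\end{equation}
In the same way, differentiating the constant $\tau_t((U_ta)^*U_tb)=\langle a,b\rangle$ gives
\begin{equation}\label{skew}
K_{mn}(t)=-K_{nm}(t)^* .
\end{equation}
So the generator of the reversed evolution is the adjoint of the forward generator.

\begin{proposition}\label{generator}
There are a frame and a rapid sequence $\eps_3$ such that $K_{nn}(t)=0$ and
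\[
\|K_{mn}(t)\|\le(1+\min(m,n))\,\eps_3(|m-n|)\qquad\text{for all }m,n,t.
\]
\end{proposition}

\begin{proof}
Start from any frame. On each $\cF_n$ solve $\dot V_t=-K_{nn}(t)V_t$ with $V_0=1$. By \eqref{skew}, $V_t$ is unitary. The frame $U_tV_t$ has generator $V_t^{-1}(K_tV_t+\dot V_t)$, whose diagonal blocks vanish. We use this frame from now on.

Let $m>n$. Since $\dot U_t$ maps $\cF_n$ into $\cP_{\le n}$, it does not contribute to $K_{mn}$. So we must bound $E_m\delta_tf$ for $f\in H_n$. Decompose $\partial f$ into its components in $H_a\otimes H_b$, with $a+b=n-s$ and $s\geq1$. There are at most $n$ components for each $s$. Lemma \ref{blocks} bounds each of them, and Lemma \ref{product}(2) applies because $m>a+b$. We obtain
\[
\|E_m\delta_tf\|\le C\,n\Big(\sum_{s\geq1}\eps_1(s)\Big)\Big(\sum_{r>m-n}(1+r)^2\eps_2(r)\Big)\|f\| .
\]
This is the required bound for $m>n$. The case $m<n$ follows from \eqref{skew}.
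\end{proof}

\subsection{Solving the equation in both directions}
Proposition \ref{generator} says that $K_t$ has order one with respect to the degree. Together with \eqref{skew}, this is what the energy method requires.

\begin{proposition}\label{solve}
For every $t_0\in[0,1]$ and $a\in\cF^\infty$, there is a unique $C^1$ curve $a(\cdot):[0,1]\to\cF^\infty$ with
\begin{equation}\label{ode}
\dot a(t)=-K_ta(t),\qquad a(t_0)=a .
\end{equation}
Its norm $\|a(t)\|$ is constant.
\end{proposition}

\begin{proof}
We use $1+m\le(1+n)(1+|m-n|)$ repeatedly. With Young's inequality, Proposition \ref{generator} shows that $K_t$ extends to a map $\cF^{k+1}\to\cF^{k}$ bounded uniformly in $t$, for every $k$. As the blocks are continuous in $t$, the map $(t,a)\mapsto K_ta$ is continuous from $[0,1]\times\cF^\infty$ to $\cF^\infty$. By \eqref{skew}, solutions have constant norm, which gives uniqueness.

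For $b=\sum b_n\in\cF^{alg}$ and $k\geq1$, \eqref{skew} gives
\[
\operatorname{Re}\langle b,K_tb\rangle_{(k)}=\sum_{m>n}\big((1+m)^{2k}-(1+n)^{2k}\big)\operatorname{Re}\langle b_m,K_{mn}b_n\rangle .
\]
For $m>n$ we have
\begin{align*}
\big((1+m)^{2k}-(1+n)^{2k}\big)(1+n)&\le2k(m-n)(1+m)^{2k-1}(1+n)\\
&\le2k(1+m-n)^k(1+m)^k(1+n)^k .
\end{align*}
By Proposition \ref{generator} and Young's inequality, it follows that
\begin{equation}\label{energy}
|\operatorname{Re}\langle b,K_tb\rangle_{(k)}|\le C_k\|b\|_{(k)}^2,\qquad C_k=2k\sum_{j\geq1}(1+j)^k\eps_3(j).
\end{equation}

Let $\Pi_N$ be the projection onto the finite dimensional space $\bigoplus_{n\le N}\cF_n$. Solve $\dot a^N=-\Pi_NK_ta^N$ in this space, with $a^N(t_0)=\Pi_Na$. By \eqref{energy} and Gronwall's lemma, $\|a^N(t)\|_{(k)}\le e^{C_k}\|a\|_{(k)}$ for all $t\in[0,1]$. So $a^N$ and $\dot a^N$ are bounded in every $\cF^{k}$, uniformly in $N$ and $t$. The inclusions $\cF^{k+1}\subset\cF^{k}$ are compact. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly on $[0,1]$ in every $\cF^{k}$. Passing to the limit in the integral form of the equation gives \eqref{ode}.
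\end{proof}

\begin{theorem}\label{flow}
Under assumption (A), there is a trace preserving $*$-isomorphism $\alpha:M_0\to M_1$ with $\alpha(A_0)=A_1$, $\alpha(\cS_0)=\cS_1$, and $\alpha(x_i)=x_i$ for $i<d$.
\end{theorem}

\begin{proof}
For a solution of \eqref{ode}, put $\alpha(U_0a(0))=U_1a(1)$. Since the equation can be solved from either end, $\alpha$ is a linear isometric bijection from $\cS_0$ onto $\cS_1$. It extends to a unitary $L^2(\tau_0)\to L^2(\tau_1)$.

By \eqref{RD}, $|T_t(a_1,\dots,a_p)|\le C^p\prod_s\|a_s\|_{(2)}$. So $T_t(a_1,\dots,a_p)$ is jointly continuous in $t$ and in $a_1,\dots,a_p\in\cF^\infty$. The integrated form of \eqref{leibniz} extends to $\cF^\infty$ by density. Its integrand is continuous, so \eqref{leibniz} itself holds on $\cF^\infty$. By the product rule, $T_t(a_1(t),\dots,a_p(t))$ is constant when the $a_s(\cdot)$ solve \eqref{ode}. In other words,
\[
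\tau_1(\alpha(f_1)\cdots\alpha(f_p))=\tau_0(f_1\cdots f_p),\qquad f_1,\dots,f_p\in\cS_0 .
\]
The case $p=1$ says that $\alpha$ preserves the trace. The case $p=2$ gives $\langle\alpha(f)^*,\alpha(g)\rangle=\langle f^*,g\rangle$, whence $\alpha(f^*)=\alpha(f)^*$. The case $p=3$ then gives
\[
\langle\alpha(h),\alpha(f)\alpha(g)\rangle=\langle h,fg\rangle,\qquad f,g,h\in\cS_0 .
\]
Thus the unitary $\alpha$ conjugates left multiplication by $f$ to left multiplication by $\alpha(f)$. Since $\cP\subset\cS_t\subset A_t$, it conjugates $A_0$ onto $A_1$ and $M_0$ onto $M_1$.

Finally let $i<d$ and $a(t)=U_t^{-1}x_i$. Differentiating $U_ta(t)=x_i$ and using $\delta_tx_i=0$ shows that $a(\cdot)$ solves \eqref{ode}. Hence $\alpha(x_i)=x_i$.
\end{proof}

\section{Applications to $q$-Gaussian algebras}

\subsection{Verification of assumption (A)}
We switch off the crossings that involve the last variable.

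\begin{proposition}\label{verify}
Let $Q$ be real symmetric with $\max|q_{ij}|<1$ and $\kappa^2:=\sum_{j=1}^dq_{dj}^2<1$. Let $Q_t$ be obtained from $Q$ by replacing $q_{ij}$ with $tq_{ij}$ whenever $i=d$ or $j=d$. Then $(Q_t)_{t\in[0,1]}$ satisfies assumption (A).
\end{proposition}

\begin{proof}
Call $d$-chord a chord carrying the letter $d$. For a pairing $\pi$ we have $Q_t(\pi)=t^{N(\pi)}Q(\pi)$, where $N(\pi)$ is the number of crossings involving at least one $d$-chord. For a word $u$ containing the letter $d$ exactly $l$ times, put $\nu(u)=|u|-l/2$. Then
\[
N(\pi)=\sum_{c\ d\text{-chord of }\pi}\nu(u_c),
\]
where $u_c$ lists the letters of the chords crossing $c$. Define $\theta_t(\emptyset)=0$ and
\[
\theta_t(u)=\nu(u)\,t^{|u|-1}\prod_kq_{du_k},\qquad \Theta_tW_u=\theta_t(u)W_u,
\]
with the Wick polynomials of $Q_t$. Writing $\pi\setminus c$ for the pairing left after deleting $c$ and its two ends, we get
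\[
\frac{d}{dt}Q_t(\pi)=\sum_{c\ d\text{-chord of }\pi}Q_t(\pi\setminus c)\,\theta_t(u_c).
\]

Now sum over the pairings of a monomial $P$. Choose one of the two ends of $c$, and rotate the word so that this end comes first. Rotation does not change crossings. The rotated monomial is $x_dx_vx_dx_w$, where $x_v\otimes x_w$ runs over the terms of $\partial\cD P$. The chords crossing $c$ are the external chords of the remaining pairing of $vw$. By Lemma \ref{wicklemma}(2),
\[
\frac{d}{dt}\tau_t(P)=b_t(\partial\cD P),\qquad b_t(f\otimes g)=\tfrac12\,\tau_t(f\,\Theta_t(g)).
\]
The same lemma shows that $b_t(F)$ is a polynomial in $t$ for each $F\in\cP\otimes\cP$.

The form $b_t$ vanishes on $H_a\otimes H_b$ for $a\neq b$. Its norm on $H_n\otimes H_n$ is half the Hilbert--Schmidt norm of $\Theta_t|_{H_n}$. The operator $\Theta_t$ is scalar on each of the mutually orthogonal spaces spanned by the rearrangements of a word. Therefore
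\[
\|\Theta_t|_{H_n}\|_{HS}^2=\sum_{|u|=n}\theta_t(u)^2\le n^2\kappa^{2n}.
\]
Since $\kappa<1$, we have $b_t=\langle B_t,\cdot\rangle$ for a vector $B_t$ satisfying (A.1)--(A.3), with $\eps(j)=j\kappa^{j/2}$.
\end{proof}

\subsection{Consequences for the isomorphism problem}

\begin{theorem}\label{main}
Let $Q$ be a real symmetric $d\times d$ matrix with $\max|q_{ij}|<1$ and $\sum_{j=1}^dq_{dj}^2<1$. Then there is a standard semicircular element $s\in\cS_Q$, free from $x_1,\dots,x_{d-1}$, such that
\[
A_Q=C^*(1,x_1,\dots,x_{d-1},s).
\]
In particular $M_Q=W^*(x_1,\dots,x_{d-1})*W^*(s)$.
\end{theorem}

\begin{proof}
Use the path of Proposition \ref{verify}. Under $\tau_0$, a pairing contributes only if its $d$-chords cross no chord. This is the moment formula for a standard semicircular element $x_d$ free from $x_1,\dots,x_{d-1}$. Take $s=\alpha(x_d)$, with $\alpha$ from Theorem \ref{flow}.
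\end{proof}

For infinitely many variables, $\tau_Q$ is again defined by \eqref{wick}, and $A_Q$ and $M_Q$ are generated by the algebras of the fin}ite corners of $Q$.

\begin{corollary}\label{mixed}
Let $1\le d\le\infty$, and let $Q$ be real symmetric with $\sup|q_{ij}|<1$ and
\[
\sum_{j\le i}q_{ij}^2<1\qquad\text{for every }i .
\]
Then $A_Q$ contains a free standard semicircular family $(s_i)$ such that
\[
C^*(1,s_1,\dots,s_k)=C^*(1,x_1,\dots,x_k)\qquad\text{for every finite }k\le d .
\]
Hence $A_Q$ is isomorphic to the $C^*$-algebra of $d$ free semicircular variables by a trace preserving map, and $M_Q\cong L(\mathbb F_d)$.
\end{corollary}

\begin{proof}
The trace is faithful on $M_Q$, so $C^*(1,x_1,\dots,x_k)$ is the algebra of the $k\times k$ corner of $Q$. Let $s_k$ be given by Theorem \ref{main} for that corner. The equalities follow by induction on $k$. Each $s_k$ is free from $C^*(1,s_1,\dots,s_{k-1})$, so the family is free.
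\end{proof}

Taking $q_{ij}=q$ gives the result announced in the introduction.

\begin{corollary}\label{iso}
If $d$ is finite and $q^2d<1$, there is a trace preserving isomorphism $M_q(d)\cong M_0(d)=L(\mathbb F_d)$ that carries $A_q(k)$ onto $A_0(k)$ for every $k\le d$. In particular it carries the generator subalgebra $W^*(x_1)$ onto a generator subalgebra of $L(\mathbb F_d)$.
\end{corollary}

\begin{example}
Take a finite or countable tree, and let $q_{ij}=q$ for adjacent vertices and $q_{ij}=0$ otherwise. Number the vertices so that each has at most one earlier neighbour. By Corollary \ref{mixed}, $M_Q$ is isomorphic to $L(\mathbb F_d)$ for every $q\in(-1,1)$, where $d$ is the number of vertices.
\end{example}

\subsection{Sharpness of the hypothesis}
Apart from the diagonal term and the case of equality, the condition of Theorem \ref{main} is necessary. The argument is of the kind used in \cite{BCKW} for infinitely many variables.

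\begin{proposition}\label{sharp}
Suppose that $\max|q_{ij}|<1$ and $\lambda^2:=\sum_{j<d}q_{dj}^2>1$, with $\lambda>0$. Let $N=W^*(x_1,\dots,x_{d-1})$. Then there is no von Neumann subalgebra $N_1\subset M_Q$ with $M_Q=N*N_1$.
\end{proposition}

\begin{proof}
Otherwise $L^2(M_Q)\ominus L^2(N)$ would be a multiple of the coarse $N$-bimodule. It contains the unit vector $x_d$. So we would have $|\langle x_d,F\#x_d\rangle|\le\|F\|_\infty$ for $F$ in the algebraic tensor product $N\otimes N^{op}$.

Let $\Xi W_u=\big(\prod_kq_{du_k}\big)W_u$. By Lemma \ref{wicklemma}(2), $\tau(x_dfx_dg)=\tau(f\,\Xi(g))$ for polynomials $f,g$ in $x_1,\dots,x_{d-1}$. Choose an orthonormal basis $(e)$ of $H_n\cap L^2(N)$ with $\Xi e=\mu_ee$, and put $F=\sum_e\mu_e\,e^*\otimes e$. Then
\[
\langle x_d,F\#x_d\rangle=\sum_e\mu_e^2=\lambda^{2n},\qquad \|F\|=\lambda^n .
\]
Lemma \ref{product}(1) now gives $\lambda^{2n}\le C(1+n)^2\lambda^n$ for all $n$, which is false.
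\end{proof}

\begin{remark}
For constant $q$, the subalgebra $M_q(d-1)$ is thus a free factor of $M_q(d)$ when $q^2d<1$, and is not when $q^2(d-1)>1$. The second statement rules out triangular isomorphisms only. It does not say whether $M_q(d)$ is abstractly a free group factor.
\end{remark}

\end{document}
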